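# The sharp loss of regularity for compressible ideal MHD at a perfectly conducting wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** Compressible ideal MHD inside a perfectly conducting wall is classically solved in spaces where one normal derivative costs two tangential derivatives, so that $H^m$ data give solutions with about $m/2$ Sobolev derivatives. We show that the true cost is $3/2$. In every smooth bounded domain and for every integer $m\ge4$, compatible $H^m$ data give solutions in $H^s$ for all $s<\frac{2m}3+\frac12$. For Baire-generic data, the solution lies in $L^2(0,\tau;H^s)$ for no $s>\frac{2m}3+\frac12$ and no $\tau>0$. In particular, the nonlinear problem is ill-posed in $H^m$.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth boundary $\Sigma$. Fix $d\in C^\infty(\overline\Omega)$, positive in $\Omega$ and equal to $\operatorname{dist}(\cdot,\Sigma)$ near $\Sigma$, and put $N=\nabla d$. With $D_t=\partial_t+u\cdot\nabla$ and $P=p+\frac12|B|^2$, the problem is
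$$
\begin{gathered}
aD_tp+\operatorname{div}u=0,\qquad \rho D_tu-B\cdot\nabla B+\nabla P=0,\qquad D_tS=0,\\
D_tB-B\cdot\nabla u+B\operatorname{div}u=0,\qquad \operatorname{div}B=0,\qquad u\cdot N=B\cdot N=0\ \text{ on }\Sigma .
\end{gathered}\tag{1.1}
$$
Here $\rho(p,S)$ is smooth on an open set, $\rho>0$, and $a=\rho_p/\rho>0$. A state $U=(P,u,B,S)$ is *admissible* if $(p,S)$ lies in that set.

For an initial datum $V$, let $U_j[V]$ be the value of $\partial_t^jU(0)$ computed formally from the equations, and let $u_j[V]$ be its velocity part. Let $\mathcal M^m\subset H^m(\Omega)$ be the set of data that are admissible on $\overline\Omega$, have a divergence-free magnetic field tangent to $\Sigma$, and satisfy
$$u_j[V]\cdot N=0\quad\text{on }\Sigma,\qquad 0\le j\le m-1.$$
This is a closed subset of an open subset of $H^m$, hence a Baire space. Put $\mathcal M^\infty=\bigcap_m\mathcal M^m$.

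Fix finitely many vector fields generating all smooth fields on $\overline\Omega$ tangent to $\Sigma$, and adjoin $\partial_t$. We write $Z^jf$ for the collection of all derivatives of $f$ of order **at most** $j$ along these fields.

### Previous results

Yanagisawa and Matsumura [YM] and Secchi [S1] solved (1.1) for $m\ge8$ in Chen's anisotropic spaces [C], which give $Z^jU\in H^k$ for $j+2k\le m$. The best result I know is due to Secchi [S3], restated for the half-space in [S4]. For $m\ge6$ it gives $j+2k\le m+1$, $j\le m$, and thus
$$U(t)\in H^{\lfloor (m+1)/2\rfloor}.$$
Recent work [WZ, JWZ, GW] uses the same ratio of two to one.

In the other direction, Ohno and Shirota [OS] proved that a *linearized* problem is ill-posed in $H^m$ for $m\ge2$. To my knowledge, neither the true size of the loss nor its occurrence for the nonlinear problem was known.

### New results

**Theorem 1.** Let $m\ge4$ be an integer and $U_0\in\mathcal M^m$. Then (1.1) has a unique solution $U\in C^1([0,T]\times\overline\Omega)$ with datum $U_0$. The time $T>0$ depends only on a bound for $\|U_0\|_{H^4}$ and on a compact set of admissible states containing the range of $U_0$. Moreover:

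- **(a)** $Z^jU\in L^\infty(0,T;H^k)$ for all integers $j,k\geq 0$ with $j+\lfloor 3k/2\rfloor\le m$.
- **(b)** $Z^jU\in C([0,T];H^s)$ for all real $s\ge2$ with $j+\frac32s<m+\frac34$.

**Theorem 2.** Let $m\ge4$. For all $U_0$ in a dense $G_\delta$ subset of $\mathcal M^m$,
$$Z^jU\notin L^2(0,\tau;H^s)\qquad\text{whenever } 0<\tau\le T,\quad s\ge2,\quad j+\tfrac32s>m+\tfrac34 .$$

Taking $j=0$, the critical Sobolev exponent is exactly $\frac{2m}3+\frac12$. For every integer $k\ge2$, the range of $j$ in (a) cannot be enlarged. The borderline case $j+\frac32s=m+\frac34$, which never occurs for integer $s$, is not decided here.

### The idea

Wang and Zhang [WZ] inserted the continuity and momentum equations into the equation for the current $\nabla\times B$. They found that the Lorentz force contributes an energy term, and that the only derivative-losing source is $a\rho B\times D_t^2u$. This trades one normal derivative for two tangential ones.

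The normal-derivative part of the current is $N\times\partial_NB$, and on the wall
$$(B\times D_t^2u)\cdot(N\times\partial_NB)=-(B\cdot\partial_NB)\,(N\cdot D_t^2u).$$
So the two tangential derivatives fall only on a *normal component*. By the divergence equations, the next normal derivative of that component costs just one tangential derivative. Two normal derivatives therefore cost three. Section 3 carries this out in block form.

Heuristically, a wave of frequency $\lambda$ and unit $H^m$ norm creates a layer of width $\lambda^{-3/2}$ and amplitude $\lambda^{-m}$. The $H^s$ norm of this layer is $\lambda^{3s/2-3/4-m}$. Section 5 subtracts such a layer to prove (b), and Section 6 shows that the resulting loss is unavoidable.

Besides standard Sobolev, trace and Moser inequalities and the boundedness of the Leray projection on $H^i(\Omega)$, we use one existence result.

**(L)** *Consider a linear symmetric hyperbolic system with coefficients in $C^\infty([0,T]\times\overline\Omega)$, a boundary matrix of constant rank on $\Sigma$, and a smooth, time-independent, maximal nonnegative boundary condition. Smooth data compatible to all orders give a unique solution in $C^\infty([0,T]\times\overline\Omega)$.*

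This follows from the anisotropic regularity theorems of [OSY, S2], applied at every order.

## 2. Normal form

Following the divergence-cleaning idea of [D], we add a scalar unknown $\psi$ to $U$. Let $V$ be a smooth admissible state whose fields $\mathring u,\mathring B$ are tangent to $\Sigma$. Evaluate $a,\rho,D_t$ at $V$, and let $L(V)U=0$ denote the system
$$
\begin{gathered}
a(D_tP-\mathring B\cdot D_tB)+\operatorname{div}u=0,\qquad D_t\psi+\operatorname{div}B=0,\\
\rho D_tu-\mathring B\cdot\nabla B+\nabla P=0,\qquad D_tS=0,\\
D_tB-a\mathring B(D_tP-\mathring B\cdot D_tB)-\mathring B\cdot\nabla u+\nabla\psi=0,
\end{gathered}\tag{2.1}
$$
with $u\cdot N=B\cdot N=0$ on $\Sigma$. Problem (1.1) is equivalent to $L(U)U=0$ with $\psi=0$. System (2.1) is symmetric hyperbolic, its boundary matrix has rank four, and the boundary condition is maximal nonnegative. Constants below may depend on a compact set of admissible states containing the range of $V$.

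Near a boundary point, use normal coordinates $y=(y',y_3)$ with $y_3=d$, and write $\partial_0=\partial_t$. Take components in an orthonormal frame $e_1,e_2,e_3=N$, and group them as
$$W=(\pi,w,v),\qquad \pi=(P,\psi),\quad w=(u_3,B_3),\quad v=(u_1,u_2,B_1,B_2,S).$$
Except in Section 6, $W$ is also multiplied by an element of a fixed partition of unity. Then
$$\mathcal AW+E\partial_3W=F,\qquad \mathcal A=\sum_{i=0}^3A^i(y,V)\partial_i,\qquad E(\pi,w,v)=(w,\pi,0),\tag{2.2}$$
with $w=0$ on $y_3=0$ and $F=G(y,V)U$. The $A^i$ are symmetric, $A^0>0$, and $G$ is smooth. Inspection of (2.1) gives two facts.

- **(S1)** $A^3=\mathring u_3A^0+\mathring B_3A'$ with $A'$ constant.
- **(S2)** Each of the blocks $\mathcal A_{w\pi},\mathcal A_{wv},\mathcal A_{\pi w},\mathcal A_{vw}$ is $\mathring B_3D_t$ multiplied on the left by a smooth matrix function of $(y,V)$.

For $j=0,1$ put $\kappa_j(t)=\sup_\Omega d^{-1}|Z^j(\mathring u\cdot N,\mathring B\cdot N)|$. Then, pointwise,
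$$|\mathcal Af|\le C(\kappa_0)|Z^1f|,\qquad |\mathcal A_{wv}f|,\ |\mathcal A_{vw}f|\le C(\kappa_0)\,y_3|Z^1f|.\tag{2.3}$$

Let $\mathcal A^\flat=\sum_{i\le2}A^i|_{y_3=0}\,\partial_i$. It does not couple $w$ with $(\pi,v)$. Hence on the wall
$$\partial_3\pi=F_w,\qquad \partial_3w=F_\pi-(\mathcal A^\flat W)_\pi.\tag{2.4}$$
Put $g=\partial_3v|_{y_3=0}$ and $h=\partial_3^2w|_{y_3=0}$. Applying $\partial_3$ to (2.2) gives, on the wall,
$$\mathcal A^\flat_{vv}g=\mathcal E_v,\qquad h+\mathcal A^\flat_{\pi v}g=\mathcal E_\pi,\qquad
\mathcal E:=\partial_3F-\mathcal A^\flat(F_w,0,0)-\sum_{i=0}^3(\partial_3A^i)\partial_iW.\tag{2.5}$$

In the $L^2$ energy identity for $(\mathcal A+E\partial_3)Y$, the only boundary term is $2\int_{y_3=0}Y_\pi\cdot Y_w$. The energy identity for $\mathcal A_{vv}$ has no boundary term.

## 3. The three-halves estimate

Write $\|\cdot\|$ for the $L^2$ norm at a fixed time, and set
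$$\|f\|_M=\sum_{j+\lfloor3k/2\rfloor\le M}\|Z^jf(t)\|_{H^k}.$$
In a boundary chart we use the fields $\partial_0,\partial_1,\partial_2,y_3\partial_3$, and write $Z^\alpha$ for monomials in them. Give $\Gamma=Z^\alpha\partial_3^k$ the *weight* $|\alpha|+\lfloor3k/2\rfloor$, and call $\Gamma$ *even* if $k$ is even. Locally, $\|f\|_M$ is equivalent to the sum of $\|\Gamma f\|$ over all $\Gamma$ of weight at most $M$.

The commutator $[\partial_3,\Gamma]$ is a combination of operators $Z^\beta\partial_3^{k+1}$ with $|\beta|<|\alpha|$. Also,
$$y_3|Z^j\partial_3^{k+1}f|\le C|Z^{j+1}\partial_3^kf|.\tag{3.1}$$
In an interior patch, $\|\cdot\|_M$ is the usual Sobolev norm including time derivatives, and the estimates below are the standard ones. We therefore treat only boundary charts.

Define
$$[V]_M=\sum\prod_l\|V\|_{M_l},$$
where the sum runs over all lists, including the empty one, with $M_l\ge5$ and $\sum_l(M_l-4)\le M-4$.

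**Lemma 3.1.** Let $M\ge4$.

(i) Let $\Gamma_1,\Gamma_2$ have weights $n_1,n_2\le M$. Suppose that $n_1+n_2\le M+1$, or that both are even and $n_1+n_2\le M+2$. Then
$$\|\Gamma_1f_1\,\Gamma_2f_2\|\le C\|f_1\|_{M_1}\|f_2\|_{M_2}$$
for some $M_1,M_2\ge4$ with $M_1+M_2=M+4$.

(ii) For smooth $G$, $\|G(y,V)\|_M\le C(\|V\|_4)[V]_M$.

*Proof.* Let $\Gamma$ have weight at most $M'-\ell$. Applying $\partial_3$ raises its weight by at most 2, and by only 1 if $\Gamma$ is even. So $\|f\|_{M'}$ controls $\Gamma f$ in the following spaces:

- in $L^2_{y_3}L^4_{y'}$, if $\ell\ge1$;
- in $H^1\subset L^4\cap L^\infty_{y_3}L^4_{y'}$, if $\ell\ge2$, or if $\ell\ge1$ and $\Gamma$ is even;
- in $L^\infty_{y_3}H^{3/2}_{y'}\subset L^\infty$, if $\ell\ge3$, or if $\ell\ge2$ and $\Gamma$ is even.

In (i), choose $M_i\ge\max(4,n_i)$ with $M_1+M_2=M+4$. The numbers $\ell_i=M_i-n_i$ sum to at least 3, or to at least 2 in the even case. Hölder's inequality gives the claim.

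In (ii), the chain rule produces products $\prod_l\Gamma_lV$ with weights $n_1\ge n_2\ge\dots\ge1$ of sum at most $M$. A single factor is immediate. Otherwise apply (i) to the first two factors, with $\max(4,n_1+n_2)$ in place of $M$, and bound each remaining factor in $L^\infty$ by $\|V\|_{n_l+3}$. If $n_1+n_2\ge4$, the indices exceed 4 by at most $M-4$ in total. If $n_1+n_2<4$, all indices equal 4. ∎

In particular, $\|V\|_4$ controls $\partial_{t,x}V$ and $Z^2V$ in $L^\infty$, and
$$\kappa_0\le C\|V\|_4,\qquad \kappa_1\le C\|V\|_5,\qquad \kappa_0(t)\le\kappa_0(0)+\int_0^t\kappa_1.\tag{3.2}$$
For a smooth solution of $L(V)U=0$, put
$$K=\|V\|_4+\kappa_1,\qquad \mathcal N_M=\sum_{\substack{M_1+M_2=M+4\\ M_1,M_2\ge4}}[V]_{M_1}\|U\|_{M_2}.$$
In the rest of this section, $\lesssim$ allows a constant $C(K)$.

**Lemma 3.2.** We have $\|F\|_M\lesssim\mathcal N_M$. For every $\Gamma$ of weight at most $M$,
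$$\mathcal A\Gamma W+E\Gamma\partial_3W=R_\Gamma,\qquad \|R_\Gamma\|\lesssim\mathcal N_M.\tag{3.3}$$

*Proof.* Here $R_\Gamma=\Gamma F-[\Gamma,\mathcal A]W$. Lemma 3.1 handles $\Gamma F$. It also handles the commutators with $A^i\partial_i$ for $i\le2$, where the weights are each at most $M$ and sum to at most $M+1$. The term $A^3[\Gamma,\partial_3]W$ is handled by (S1) and (3.1).

There remain the terms $\Gamma_1A^3\,\Gamma_2\partial_3W$ with $\Gamma_1\ne1$. If $\Gamma_1$ is a single tangential field, then $|\Gamma_1A^3|\lesssim y_3$ and (3.1) applies. Otherwise $\Gamma_2\partial_3$ has weight at most $M$, and the weights of $\Gamma_1$ and $\Gamma_2\partial_3$ sum to at most $M+2$. The value $M+2$ is possible only when both are even. So Lemma 3.1(i) applies. ∎

**Proposition 3.3.** For $M\ge4$,
$$\|U(t)\|_M\le C\Big(\sup_{[0,t]}\kappa_0\Big)\Big\{C(K(0))\,\mathcal N_M(0)+\int_0^tC(K)\,\mathcal N_M\Big\}.\tag{3.4}$$

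*Proof.* Let $\Gamma=Z^\alpha\partial_3^k$ have weight at most $M$, and put $j=|\alpha|$. We bound $\|\Gamma W\|$ by the right side of (3.4), by induction on $k$.

*Step 1: $k=0$.* We have
$$(\mathcal A+E\partial_3)\Gamma W=R_\Gamma+E[\partial_3,\Gamma]W.$$
The last term has weight at most $M$, and $\Gamma w=0$ on the wall. The energy identity gives the bound.

*Step 2: $k=1$* (compare [S3]). Now $E[\partial_3,\Gamma]W$ consists of terms $EZ^\beta\partial_3^2W$ with $|\beta|\le M-2$. These are $\lesssim\mathcal N_M$ in $L^2$, by (2.3) and (3.3) for $Z^\beta\partial_3$. Put
$$Y=\Gamma W-(Z^\alpha F_w,0,0).$$
First derivatives of $Z^\alpha F$ have weight at most $M$. Hence $\|(\mathcal A+E\partial_3)Y\|\lesssim\mathcal N_M$, and $Z^\alpha F$ itself is bounded by integrating its time derivative. By (2.4), $Y_\pi=0$ on the wall. The energy identity again gives the bound.

*Step 3: $k\ge2$, the component $v$.* Since $\lfloor3(k-2)/2\rfloor+3=\lfloor3k/2\rfloor$,
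$$\|Z^{j+3}\partial_3^{k-2}W\|\lesssim\mathcal N_M.$$
Using (3.3) for $Z^{j+2}\partial_3^{k-2}$ and (2.3), we deduce
$$\|Z^{j+2}\partial_3^{k-1}(\pi,w)\|\lesssim\mathcal N_M.$$
Next use the $w$-rows of (3.3) for $Z^{j+1}\partial_3^{k-1}$, which has weight at most $M$. By (2.3), (3.1) and the last two bounds,
$$\|Z^{j+1}\partial_3^k\pi\|\lesssim\mathcal N_M+\|Z^{j+2}\partial_3^{k-1}(\pi,w)\|+\|y_3Z^{j+2}\partial_3^{k-1}v\|\lesssim\mathcal N_M.$$
Finally, the $v$-rows of (3.3) for $\Gamma$ give
$$\|\mathcal A_{vv}\Gamma v\|\lesssim\mathcal N_M+\|Z^{j+1}\partial_3^k\pi\|+\|y_3Z^{j+1}\partial_3^kw\|\lesssim\mathcal N_M.$$
The energy identity for $\mathcal A_{vv}$ bounds $\Gamma v$.

*Step 4: $k\ge2$, the components $\pi,w$.* Let $\Gamma'=Z^\alpha\partial_3^{k-1}$, which has weight at most $M-1$. Then
$$\|\Gamma(\pi,w)\|\le\|R_{\Gamma'}\|+C(\kappa_0)\|Z^1\Gamma'W\|.$$
The second term is covered by the induction hypothesis. For the first, integrate in time the identity $\partial_tR_{\Gamma'}=R_{\partial_t\Gamma'}+[\partial_t,\mathcal A]\Gamma'W$, whose right side is $\lesssim\mathcal N_M$ in $L^2$. ∎

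For a nonlinear solution, $V=U$, we also have
$$\kappa_1\le C(\|U\|_4).\tag{3.5}$$
Indeed, for each tangential field $Z$,
$$Z\partial_3w=(ZF-\mathcal AZW-[Z,\mathcal A]W)_\pi .$$
By (2.3), the right side is bounded in terms of the sup norms of $Z^2U$ and $\partial_{t,x}U$. Since $Zw=0$ on the wall, (3.5) follows.

## 4. Existence and proof of Theorem 1(a)

**Proposition 4.1.** For $U_0\in\mathcal M^\infty$, problem (1.1) has a smooth solution on $[0,T]$, with $T$ as in Theorem 1. On $[0,T]$:

(i) $\|U\|_M\le C(\|U_0\|_{H^M})$ for every $M\ge4$.

(ii) If $\Lambda\ge1$ and $\|U_0\|_{H^M}\le C_M\Lambda^{M-4}$ for all $M\ge4$, then $\|U\|_M\le C_M'\Lambda^{M-4}$, with $C_M'$ independent of $\Lambda$.

(iii) Two such solutions satisfy $\|U'-U\|_{H^i}\le C\|U_0'-U_0\|_{H^i}$ for $i=0,1$, where $C$ has the same dependence as $T$.

*Proof.* *Local existence.* The induction equation implies
$$(D_t+\operatorname{div}u)\operatorname{div}B=0,\qquad (D_t+\operatorname{div}u)(B\cdot N)=B\cdot\nabla(u\cdot N).$$
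So the formal Taylor series of the solution at $t=0$ satisfies both magnetic constraints. With $\psi=0$ it formally solves $L(U)U=0$ and both boundary conditions. Borel summation gives a smooth $U^{(0)}$ with this Taylor series that satisfies the boundary conditions.

Define $U^{(n+1)}$ by $L(U^{(n)})U^{(n+1)}=0$ with datum $U_0$. Inductively, all iterates have the same Taylor series at $t=0$, so (L) applies.

Suppose $\|U^{(n)}\|_5\le R$. On a short interval depending on $R$, the range of $U^{(n)}$ stays in a fixed compact admissible set, and $\kappa_0\le\kappa_0(0)+1$ by (3.2). Then (3.4) gives
$$\|U^{(n+1)}(t)\|_5\le C_0+C(R)\int_0^t\|U^{(n+1)}\|_5$$
with $C_0$ independent of $R$. For large $R$ and short time, the bound $R$ is therefore preserved.

Once the norms of order less than $M$ are bounded, $\mathcal N_M\le C(1+\|V\|_M+\|U\|_M)$. Gronwall's inequality for $\max_{l\le n}\|U^{(l)}\|_M$ then bounds every higher norm on the same interval. The iteration contracts in $L^2$ for short time, so it converges in $C^\infty$ to a solution of $L(U)U=0$.

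For this solution, $f=\operatorname{div}B$ satisfies
$$D_tf+f\operatorname{div}u+\Delta\psi=0,\qquad D_t\psi+f=0,\qquad \partial_N\psi|_\Sigma=0.$$
Gronwall's inequality for $\|f\|^2+\|\nabla\psi\|^2$ gives $f=0$, and then $\psi=0$. So $U$ solves (1.1).

*Uniform bounds.* Use (3.4) with $V=U$ and $M=4$, together with (3.2) and (3.5). A continuity argument bounds $\|U\|_4$ and keeps the range in a compact admissible set, up to a time $T$ as in the statement and as long as the solution is smooth. Induction on $M$ and Gronwall's inequality give (i). If the smooth solution ended before $T$, it would have a limit in $\mathcal M^\infty$ and could be restarted. So it exists on $[0,T]$.

For (ii), Moser's inequality gives $\|U(0)\|_M\le C\Lambda^{M-4}$. If (ii) holds at orders below $M$, then $\mathcal N_M\le C(\|U\|_M+\Lambda^{M-4})$. Gronwall's inequality completes the induction.

*Differences.* The difference $X=U'-U$ satisfies
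$$L(U)X=GX,\qquad \|G\|_{H^2}+\|\partial_tG\|_{H^1}\le C,\tag{4.1}$$
where $G$ is a smooth function of $(U,U',\nabla U')$. The $L^2$ estimate follows from the energy identity and needs only $C^1$ bounds on the solutions.

In the local form (2.2) of (4.1), the quantities $F$, $\partial_{t,x}F$ and $\partial_tX$ are bounded in $L^2$ by $C\|X\|_{H^1}$. The coefficients are Lipschitz. Steps 1 and 2 of Proposition 3.3, for operators of weight one, give the $H^1$ estimate. ∎

The next lemma is a quantitative nonlinear version of a construction of Rauch and Massey [RM]. From now on, $\lambda\to\infty$ through powers of 2.

**Lemma 4.2.** Let $U_0\in\mathcal M^m$ and $\eta=\delta_\lambda\lambda^{-m}$, where $1/\log\lambda\le\delta_\lambda\to0$. Let $V^\lambda$ be smooth, with divergence-free magnetic field tangent to $\Sigma$, and suppose
$$\|V^\lambda-U_0\|_{H^i}\le C\eta\lambda^i\ \ (0\le i\le m),\qquad \|V^\lambda\|_{H^i}\le C_i\eta\lambda^i\ \ (i>m).\tag{4.2}$$
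For large $\lambda$, one can change $P$ and the normal velocity near $\Sigma$, and nothing else, to obtain $U_0^\lambda\in\mathcal M^\infty$ with
$$\|U_0^\lambda-U_0\|_{H^i}\le C\eta\lambda^i\ \ (0\le i\le m),\qquad \|U_0^\lambda\|_{H^i}\le C_i\Lambda^{i-m}\ \ (i\ge m),$$
where $\Lambda=\lambda\log^2\lambda$.

*Proof.* We may cut off the coefficients in the formulas for $U_j$ outside a neighbourhood of the range of $U_0$. On bounded subsets of $H^m$, the Moser and product inequalities give
$$\|U_j[V]\|_{H^i}\le C(1+\|V\|_{H^{i+j}}),\qquad \|U_j[V]-U_j[U_0]\|_{H^i}\le C\|V-U_0\|_{H^{i+j}},\tag{4.3}$$
the second for $i+j\le m$.

When $u$ and $B$ are tangent to $\Sigma$, the normal-derivative terms in the equations for $(P,u_3)$ on $\Sigma$ are
$$\partial_t\binom P{u_3}=J\partial_3\binom P{u_3}+\cdots,\qquad J=-\begin{pmatrix}0&a^{-1}+|B|^2\\ \rho^{-1}&0\end{pmatrix}.$$
Let $\chi\in C_c^\infty(\mathbb R)$ equal 1 near 0. Adding $\frac{d^j}{j!}\chi(\lambda d)k_j(y')$ to $(P,u_3)$ leaves the conditions of order less than $j$ unchanged. It changes the defect $f_j=u_j[V]\cdot N|_\Sigma$ by the second component of $J^jk_j$. We therefore choose $k_j=-J^{-j}(0,f_j)$ successively for $j=0,1,\dots$.

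For $j<m$, (4.2), (4.3), the trace inequality $\|f\|_{L^2(\Sigma)}^2\le C\|f\|\,\|f\|_{H^1}$ and interpolation give
$$\|f_j\|_{H^i(\Sigma)}\le C\eta\lambda^{i+j+1/2}\qquad(i\ge0).$$
The same bound holds for $k_j$, since $\|V\|_{C^i}\le C\lambda^i$. The correction thus has $H^i$ norm at most $C\eta\lambda^i$, and (4.2) is preserved.

For $j\ge m$, the first inequality in (4.3) gives in the same way $\|k_j\|_{H^i(\Sigma)}\le C_{ij}\lambda^{i+j+1/2-m}$. Each correction preserves bounds of the form $\|V\|_{H^i}\le C\lambda^{\max(i-m,0)}$.

The $k_j$ depend only on boundary jets. So, having determined them, we may replace $\chi(\lambda d)$ by $\chi(R_j\Lambda d)$ for $j\ge m$, with $R_j\ge1$. The $j$-th correction then has $H^i$ norm at most
$$C'_{ij}\,\lambda^{j+1/2-m}(R_j\Lambda)^{i-j-1/2}.$$
Choose $R_j$ so that $C'_{ij}R_j^{-1/2}\le2^{-j}$ for $i\le j$. The series over $j\ge m$ converges in $C^\infty$. Its $H^i$ norm is at most $C\lambda^{i-m}/\log\lambda$ for $i\le m$, and at most $C_i\Lambda^{i-m}$ for $i\ge m$. ∎

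**Proof of existence, uniqueness and (a).** Extend $U_0$ to $\widetilde U\in H^m(\mathbb R^3)$. Let $V^\lambda$ be the restriction of the Fourier truncation $\widetilde U_{\le\lambda}$, with the Leray projection applied to its magnetic field. Then (4.2) holds with
$$\delta_\lambda=\|\widetilde U_{>\lambda}\|_{H^m}+\lambda^{-1}\|\widetilde U_{\le\lambda}\|_{H^{m+1}}+1/\log\lambda\longrightarrow0.$$
Lemma 4.2 gives data $U_0^\lambda\in\mathcal M^\infty$ converging to $U_0$ in $H^m$.

By Proposition 4.1, their solutions $U^\lambda$ are bounded in $\|\cdot\|_m$ on $[0,T]$ and Cauchy in $C([0,T];L^2)$. They are bounded in $H^3$, so interpolation and the equation give convergence in $C^1([0,T]\times\overline\Omega)$. The limit solves (1.1) and satisfies (a). Uniqueness, and Lipschitz dependence in $L^2$, follow from the $L^2$ difference estimate. ∎

## 5. Proof of Theorem 1(b)

Keep these approximations and put $X=\lambda^m(U^{2\lambda}-U^\lambda)$. Write $f\prec\lambda^\gamma$ if $f\le C_\nu\lambda^{\gamma+\nu}$ on $[0,T]$ for every $\nu>0$. Lemma 4.2 and Proposition 4.1 give
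$$\|X(0)\|_{H^2}\le C\lambda^2,\qquad \|X\|_{H^i}\le C\lambda^i\ \ (i=0,1),\qquad \|Z^jX\|_{H^k}\prec\lambda^{m+j+3k/2}\ \ (j,k\ge0).\tag{5.1}$$

We use the following principle, for the norm of $H^k(\Omega)$ or of $L^2(\Sigma)$.

**(I)** *If $f$ has norm $\prec\lambda^\gamma$, and $Z^jf$ has norm $\prec\lambda^{j+C}$ for all $j$ with a fixed $C$, then $Z^jf$ has norm $\prec\lambda^{j+\gamma}$.*

To prove it, let $n_j$ be the supremum in time of the norm of $Z^jf$. Taylor's formula along the flow of each tangential field gives the Landau–Kolmogorov inequality $n_j^2\le Cn_{j-1}n_{j+1}$. Hence $n_j\le Cn_0^{1-j/l}n_l^{j/l}$ for $l>j$, and we take $l$ large.

Writing $|\cdot|_\Sigma$ for the $L^2$ norm on the wall, we obtain
$$\|Z^jX\|_{H^i}\prec\lambda^{i+j}\ \ (i=0,1),\qquad |Z^jX|_\Sigma\prec\lambda^{j+1/2}.\tag{5.2}$$

**Lemma 5.1.** $\|X\|_{H^2}\prec\lambda^{9/4}$.

*Proof.* Localize (4.1) to the form (2.2), with coefficients from $V=U^\lambda$.

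*Estimates on the wall.* In (2.5), the term containing a derivative of $G$ is bounded using the trace embedding $H^1(\Omega)\subset L^4(\Sigma)$. Together with (2.4), this gives
$$|\mathcal E|_\Sigma\le C\Big(\sum_{\text{charts}}|g|_\Sigma+|Z^1X|_\Sigma+\|X\|_{H^1}\Big).$$
The equation $\mathcal A^\flat_{vv}g=\mathcal E_v$ is a symmetric hyperbolic system on the wall with Lipschitz coefficients. By (5.1) and the trace inequality, $|g(0)|_\Sigma\le C\lambda^{3/2}$. Summing the energy estimates over the charts and using (5.2), we get $|g|_\Sigma\prec\lambda^{3/2}$. Now (I) and (2.5) yield
$$|\mathcal E|_\Sigma\prec\lambda^{3/2},\qquad |Z^jg|_\Sigma\prec\lambda^{j+3/2},\qquad |Z^jh|_\Sigma\prec\lambda^{j+5/2}.\tag{5.3}$$

*The layer.* Put $\mu=\lambda^{3/2}$ and fix $\zeta\in C_c^\infty(\mathbb R)$ with $\zeta'(0)=1$. Define
$$Y^c=(\pi^c,w^c,v^c)=\big(-\mu^{-1}\zeta(\mu y_3)\,\mathcal A^\flat_{ww}h,\ \ \zeta'(\mu y_3)\,h,\ \ \mu\,\zeta''(\mu y_3)\,g\big).$$
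By (2.5),
$$(\mathcal A^\flat+E\partial_3)Y^c=\mu\,\zeta''(\mu y_3)(\mathcal E_\pi,0,\mathcal E_v)+\mathcal A^\flat(\pi^c,0,0).$$
By (5.3), the two terms have $L^2$ norms $\prec\mu^{1/2}\lambda^{3/2}$ and $\prec\mu^{-3/2}\lambda^{9/2}$. Both quantities equal $\lambda^{9/4}$. Likewise,
$$\|Y^c\|\prec\lambda^{9/4},\qquad \|(\mathcal A-\mathcal A^\flat)Y^c\|\le C\|y_3\,\partial_{t,y}Y^c\|\prec\lambda^{9/4}.$$

*The remainder.* The function $Y=\partial_3^2W-Y^c$ satisfies $Y_w=0$ on the wall. Since the $A^i$ are bounded in $H^3$ and $G$ is bounded in $H^2$,
$$\|(\mathcal A+E\partial_3)\partial_3^2W\|\le C\big(\|X\|_{H^2}+\|Z^1X\|_{H^1}\big).$$
Moreover,
$$\|X\|_{H^2}\le C\sum_{\text{charts}}\|\partial_3^2W\|+C\|Z^1X\|_{H^1},$$
and the last term is $\prec\lambda^2$. The energy identity for $Y$ has no boundary term. Summing over charts and applying Gronwall's inequality gives $\|Y\|\prec\lambda^{9/4}$, and the lemma follows. ∎

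By (I), $\|Z^jX\|_{H^2}\prec\lambda^{j+9/4}$. Interpolate this with the last bound in (5.1), taking $k$ arbitrarily large. For $s\ge2$ we get $\|Z^jX\|_{H^s}\prec\lambda^{j+9/4+3(s-2)/2}$, that is,
$$\|Z^j(U^{2\lambda}-U^\lambda)\|_{H^s}\prec\lambda^{\,j+\frac32s-\frac34-m}.$$
Under the hypothesis of (b), this is summable over dyadic $\lambda$. Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

**Proposition 6.1.** Let $\bar U_0\in\mathcal M^\infty$ with $\bar B_0\not\equiv0$ on $\Sigma$. Let $s\ge2$ and $j+\frac32s>m+\frac34$. There are data $U_0^\lambda\in\mathcal M^\infty$ converging to $\bar U_0$ in $H^m$ such that $\|Z^jU^\lambda\|_{L^2(0,\tau;H^s)}$ is unbounded for every small $\tau>0$.

*Proof.* We put an oscillation into the trace $g=\partial_3v|_\Sigma$. Step 3 shows that it persists, while Step 4 shows that a uniform bound would force it to disappear.

**Step 1: the phase.** Let $\bar U$ be the smooth solution with datum $\bar U_0$, and evaluate $a,\rho,\mathcal A$ at $\bar U$. Work in a chart around a boundary point where $\bar B_0\ne0$. For a real function $\varphi(t,y')$ on the wall, put
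$$\omega=\partial_t\varphi+\bar u\cdot\nabla\varphi,\qquad b=\bar B\cdot\nabla\varphi.$$
Choose $\varphi$ to solve the linear transport equation
$$b=\omega\sqrt{\rho(1+a|\bar B|^2)},$$
with $b>0$ on $[0,\tau]\times\overline{\mathcal O}$ for a small disk $\mathcal O$ and small $\tau$. This is the phase of the cusp (slow) resonance.

Let $\sigma=\sum_{i\le2}A^i|_{y_3=0}\,\partial_i\varphi$. By (S2), $\sigma$ does not couple $w$ with $(\pi,v)$. For $v=(u',B',S)$, system (2.1) gives
$$\sigma_{ww}=\begin{pmatrix}\rho\omega&-b\\-b&\omega\end{pmatrix},\qquad (\sigma_{\pi v}v)_P=\nabla\varphi\cdot u'-a\omega\,\bar B\cdot B',$$
$$\sigma_{vv}v=\big(\rho\omega u'-bB',\ \ \omega B'+a\omega(\bar B\cdot B')\bar B-bu',\ \ \omega S\big).$$
Note that $\rho\omega^2-b^2=-a\rho\omega^2|\bar B|^2\ne0$. Splitting $u',B'$ into parts parallel and perpendicular to $\bar B$, and putting $r=(b\bar B,\rho\omega\bar B,0)$, we find
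$$\sigma_{ww}\text{ is invertible},\qquad \ker\sigma_{vv}=\mathbb Rr,\qquad (\sigma_{\pi v}r)_P=\rho\omega^2\ne0.\tag{6.1}$$

**Step 2: the data.** Let $\eta=\lambda^{-m}/\log\lambda$, and fix a real $\theta\in C_c^\infty(\mathcal O)$, $\theta\not\equiv0$. Add to $\bar u_0$ the field
$$\eta\lambda^{3/2}\,y_3\,\chi(\lambda y_3)\,\theta(y')\cos(\lambda\varphi(0,y'))\sum_{l=1,2}\bar B_l(0,y',0)\,e_l .$$
Its $H^i$ norm is $O(\eta\lambda^i)$, so Lemma 4.2 produces $U_0^\lambda\in\mathcal M^\infty$.

Let $W$ denote the frame components of $U^\lambda-\bar U$, without a cutoff. The correction in Lemma 4.2 does not change $v$, so
$$g(0)=\eta\lambda^{3/2}\,\theta\cos(\lambda\varphi)\,(\bar B,0,0).\tag{6.2}$$
Proposition 4.1 and the trace inequality give
$$\|W\|\le C\eta,\qquad \|W\|_{H^1}\le C\eta\lambda,\qquad \|W\|_{H^3}\le C,\qquad |W|_\Sigma\le C\eta\lambda^{1/2}.\tag{6.3}$$

The function $W$ solves (2.2) with $F=GW+Q$, where $G$ is smooth and independent of $\lambda$. After eliminating $\partial_tW$ by the equation, $Q$ is a sum of products $W\cdot W$ and $W\cdot\nabla W$ with coefficients smooth in $(t,y,W)$.

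Interpolate the $L^2$ and $H^3$ bounds and use the trace inequality. Uniformly in $t$ and $y_3$, this gives $\|\nabla^iW\|_{L^2_{y'}}\le C\eta^{(5-2i)/6}$ for $i=0,1,2$. Consequently,
$$\|Q\|_{L^1_{y'}}\le C\eta^{4/3},\qquad \|\partial_3Q\|_{L^1_{y'}}\le C\eta.\tag{6.4}$$

**Step 3: the oscillation persists.** By (2.4) and (2.5), on the wall
$$(\mathcal A^\flat_{vv}+G_1)g=L_1W+L_2Q+\partial_3Q_v.\tag{6.5}$$
Here $G_1$ is a smooth matrix and $L_1,L_2$ are first-order operators in $(t,y')$ with smooth coefficients, all independent of $\lambda$.

Lax's geometric optics construction [La] gives
$$\Phi=e^{-\mathrm i\lambda\varphi}\sum_{n=0}^m\lambda^{-n}\phi_n(t,y'),\qquad \phi_0(0)=\theta r,\qquad (\mathcal A^\flat_{vv}+G_1)^{\mathsf T}\Phi=O(\lambda^{-m}),$$
where $\mathsf T$ denotes the formal transpose. Indeed, by (6.1) the part of $\phi_n$ orthogonal to $r$ is determined algebraically. The part along $r$ solves a transport equation along $\sum_{i\le2}(r\cdot A^i_{vv}r)\partial_i$, whose time component is positive. For small $\tau$, the amplitudes remain compactly supported in $\mathcal O$.

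Put $\gamma(t)=\int A^0_{vv}g\cdot\Phi\,dy'$. By (6.2) and nonstationary phase,
$$\gamma(0)=\eta\lambda^{3/2}(c_0+o(1)),\qquad c_0=\tfrac12\int\rho b|\bar B|^2\theta^2\,dy'\Big|_{t=0}>0.$$
Test (6.5) against $\Phi$ on $(0,t)\times\mathcal O$, and integrate all derivatives in $(t,y')$ by parts. Since $g$ is bounded, (6.3) and (6.4) give
$$|\gamma(t)-\gamma(0)|\le C(1+\lambda t)(\eta\lambda^{1/2}+\eta^{4/3})+C\eta+C\lambda^{-m}\le\eta\lambda^{3/2}(Ct+o(1)).$$
After decreasing $\tau$, we have for all large $\lambda$
$$\operatorname{Re}\gamma(t)\ge\tfrac12c_0\,\eta\lambda^{3/2},\qquad 0\le t\le\tau.\tag{6.6}$$

**Step 4: a uniform bound excludes the oscillation.** Suppose that $\|Z^jU^\lambda\|_{L^2(0,\tau;H^s)}\le C$. Put $\varepsilon=\lambda^{-1/2}$. On $\mathcal Q=(0,\tau)\times\mathcal O\times(0,1)$, define $\mathcal W=(\hat\pi,\hat w,\hat v)$ by
$$W(t,y',\varepsilon^3z)=\eta\,e^{\mathrm i\lambda\varphi}\,(\varepsilon^2\hat\pi,\ \varepsilon\hat w,\ \hat v)(t,y',z).$$
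Since $\psi=0$, we have $\hat\pi=(\hat P,0)$.

For $\phi\in C_c^\infty((0,\tau)\times\mathcal O)$, let $\hat v_\phi(z)=\iint\phi\,\hat v\,dt\,dy'$. As $\nabla_{y'}\varphi\ne0$, we may integrate by parts $j$ times in $y'$, gaining $\lambda^{-j}$. Scaling the $H^s$ seminorm then gives
$$|\hat v_\phi|_{\dot H^s(0,1)}\le C\|\phi\|_{C^j}\,\eta^{-1}\lambda^{-j}\varepsilon^{3(s-1/2)}=C\|\phi\|_{C^j}\,\lambda^{m+\frac34-j-\frac32s}\log\lambda\longrightarrow0.$$
By Poincaré's inequality, there are polynomials $p_{\lambda,\phi}$ of degree less than $s$ with
$$\|\hat v_\phi-p_{\lambda,\phi}\|_{H^s(0,1)}\le o(1)\,\|\phi\|_{C^j}.\tag{6.7}$$
Expanding a general test function in a Fourier series in $z$, we conclude that
$$\partial_z^{2l}\hat v\to0\ \text{ in }\mathcal D'(\mathcal Q)\qquad\text{if }2l\ge s.\tag{6.8}$$

*Claim: $\mathcal W\to0$ in $\mathcal D'(\mathcal Q)$.*

Let $\mathfrak T$ be the algebra generated by $\partial_t,\partial_1,\partial_2,z\partial_z$ and smooth functions of $(t,y')$. It satisfies $\partial_z\mathfrak T\subset\mathfrak T\partial_z$. Taylor expansion of the coefficients at $y_3=0$, where $A^3$ vanishes, turns (2.2) into
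$$\big(\varepsilon^{-3}E\partial_z+\mathrm i\varepsilon^{-2}\sigma+\mathcal T+\varepsilon\mathcal R_\varepsilon\big)(\varepsilon^2\hat\pi,\varepsilon\hat w,\hat v)=\eta^{-1}e^{-\mathrm i\lambda\varphi}Q.\tag{6.9}$$
Here $\mathcal T$ has entries in $\mathfrak T$, and $\mathcal R_\varepsilon$ is a differential operator with coefficients bounded in $C^\infty$. By (6.4), the right side tends to zero in $L^1(\mathcal Q)$.

Since $W$ is bounded, $\varepsilon^n\mathcal W\to0$ for large $n$. We descend in $n$. Suppose that $\varepsilon^{n+1}\mathcal W\to0$ in $\mathcal D'$ for some $n\ge0$, and write $f\equiv0$ if $\varepsilon^nf\to0$ in $\mathcal D'$. By the Banach–Steinhaus theorem, this relation is preserved by differential operators with coefficients bounded in $C^\infty$.

Multiply the $\pi$-rows of (6.9) by $\varepsilon^2$ and the $w$-rows by $\varepsilon$. Using $\varepsilon\mathcal W\equiv0$, the three block rows become
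$$\partial_z\hat w+\mathrm i\sigma_{\pi v}\hat v\equiv0,\qquad
\partial_z\hat\pi+\mathrm i\sigma_{ww}\hat w\equiv0,\qquad
\mathrm i\varepsilon^{-2}\sigma_{vv}\hat v+\mathrm i\sigma_{v\pi}\hat\pi+\mathcal T_{vv}\hat v\equiv0.$$
We draw four consequences, using (6.1) and the symmetry of $\sigma$.

1. The third relation, multiplied by $\varepsilon^2$, gives $\hat v\equiv qr$, where $q=r\cdot\hat v/|r|^2$.
2. Its scalar product with $r$ has no singular term, and gives $\hat P\equiv\mathcal T_1q$ with $\mathcal T_1\in\mathfrak T$.
3. The second relation gives $\hat w\equiv\mathrm i\sigma_{ww}^{-1}(\partial_z\hat P,0)$.
4. The $P$-component of the first relation then gives $q\equiv\mathcal T_2\partial_z^2q$ with $\mathcal T_2\in\mathfrak T$.

Iterating the last relation gives $q\equiv\mathcal T^{(l)}\partial_z^{2l}q$ with $\mathcal T^{(l)}\in\mathfrak T$, for every $l$. By (6.8), $q\equiv0$. Items 1–3 then give $\mathcal W\equiv0$. Descending to $n=0$ proves the claim.

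By the claim and (6.7), the polynomials $p_{\lambda,\phi}$ tend to zero as distributions. Their degrees are bounded, so they tend to zero in every norm. Hence $\hat v_\phi\to0$ in $H^s(0,1)\subset C^1[0,1]$. In particular $\partial_z\hat v_\phi(0)\to0$, which means
$$\iint e^{-\mathrm i\lambda\varphi}\,\phi\,g\,dt\,dy'=o(\eta\lambda^{3/2}).$$
Apply this to the components of $\beta(t)A^0_{vv}\phi_n$, where $0\le\beta\in C_c^\infty(0,\tau)$ and $\beta\not\equiv0$. It gives $\int\beta\gamma\,dt=o(\eta\lambda^{3/2})$, contradicting (6.6). ∎

**Proof of Theorem 2.** The data in $\mathcal M^\infty$ with $B\not\equiv0$ on $\Sigma$ are dense in $\mathcal M^m$. To see this, take the approximations $V^\lambda$ of Section 4. If the magnetic field vanishes on $\Sigma$, add to it the divergence-free tangent field $\eta\,\nabla d\times\nabla x_1$. Then apply Lemma 4.2, which does not change $B$.

Cover $\mathcal M^m$ by countably many open sets $\mathcal U$ on which the time $T$ and the bounds of Theorem 1(a) are uniform. For integers $j\ge0$, $n\ge1$ and rational $s\ge2$ with $j+\frac32s>m+\frac34$, consider
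$$\big\{U_0\in\mathcal U:\ \|Z^jU\|_{L^2(0,T/n;H^s)}\le n\big\}.$$
This set is closed in $\mathcal U$, by continuous dependence in $L^2$ and weak lower semicontinuity of the norm. It has empty interior, by the density just proved and Proposition 6.1.

The union of these countably many sets is meagre, and it contains every datum for which the conclusion of Theorem 2 fails. Baire's theorem completes the proof. ∎
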